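\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\p{\partial}
\def\K{\mathcal K}

\begin{document}

\title{Multisections are unique up to stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any two multisections of a compact connected manifold of dimension at least three, smooth or PL, become isotopic after stabilizations, provided that they agree near the boundary. In dimensions three and four this recovers the uniqueness theorems of Reidemeister--Singer and Gay--Kirby. In higher dimensions it answers a question of Ben Aribi, Courte, Golla and Moussard. We also show that a multisection can be prescribed arbitrarily on the boundary. The proofs treat multisections as colorings. With enough spare colors, any two are related by Pachner and dipole moves, and when the spare colors are removed these moves turn into stabilizations.
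\end{abstract}

\maketitle

\section{Introduction}

In dimension three, every closed connected manifold has a Heegaard splitting, and the Reidemeister--Singer theorem \cite{Rei,Sin} says that any two splittings become isotopic once enough trivial handles are added. Gay and Kirby \cite{GK} proved both statements for trisections of $4$--manifolds. Their uniqueness proof combines Cerf theory with Waldhausen's classification of the Heegaard splittings of $\sharp^k(S^1\times S^2)$.

Ben Aribi, Courte, Golla and Moussard \cite{BCGM} defined multisections and their stabilizations in every dimension, proved existence in dimension five, and asked whether uniqueness holds. Courte, Moussard, Ren and Zhou \cite{CMRZ} recently proved existence for closed manifolds of every dimension. They record uniqueness as open above dimension four \cite[Question~7.1]{CMRZ}. We prove it in all dimensions.

Our manifolds are compact and are either all smooth or all PL. They may have boundary and need not be orientable. Write $[n]=\{1,\dots,n\}$. For a nonempty finite set $J$ let $V_J=\R^J/\R(1,\dots,1)$, and give the color $j$ to the closed cone on which $\xi_j$ is the largest coordinate. Color $V_J\times\R^p$ through its first factor. The {\em standard ball} $B(J,p)$ is a convex ball about the origin of $V_J\times \R^p$, and the {\em standard sphere} $S(J,p)$ is its boundary.

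\begin{definition}
A {\em coloring} of a $d$--manifold $X$ is a covering by finitely many closed sets $X_i$, some possibly empty, with the following local form. A point that lies in $X_i$ exactly for $i\in I$ has a neighborhood isomorphic to $V_I\times\R^{d+1-|I|}$, or to the product of $V_I$ with a half-space if the point is on $\p X$. The manifolds $X_I=\bigcap_{i\in I}X_i$ are the {\em strata}, and the intersection of all the colors is the {\em central} stratum. The {\em frontier} of a component of $X_I$ is the union of the smaller strata in it. It is colored by the colors outside $I$.
\end{definition}

We call a stratum $X_I$ a {\em $1$--handlebody} if it is obtained from a collar on $X_I\cap\p X$ by attaching $0$-- and $1$--handles at the inner end. For closed $X$ this is the usual notion.

\begin{definition}[\cite{BCGM,CMRZ}]
A {\em multisection} of an $(n+1)$--manifold is a coloring with colors in $[n]$ such that $X_I$ is a $1$--handlebody for every $I\neq[n]$. The central stratum $\Sigma=X_{[n]}$ is a surface.
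\end{definition}

\begin{remark}
If $X$ is connected, then every stratum of a multisection is connected and nonempty. Indeed, the frontier of a component $W$ of $X_i$ is connected and is multisected by the other $n-1$ colors (for $n=2$ it is just a surface). By induction, $W$ and each of its faces meet exactly one component of $\Sigma$. So adjacent components meet the same component of $\Sigma$, and the claim follows.
\end{remark}

\begin{theorem}[Existence]\label{T:E}
Let $X$ be a connected manifold of dimension $n+1\geq3$. Every coloring of $\p X$ with colors in $[n]$ is the restriction of a multisection of $X$.
\end{theorem}

For closed $X$ this is the theorem of \cite{CMRZ}. For boundaries carrying an open book or a relative fibration it is due to Gay and Kirby in dimension four and to Dissler \cite{Dis} in dimension five. We give a proof because its construction is the basis of our uniqueness argument.

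\begin{definition}[Stabilization \cite{BCGM}]
Let $[n]=J_+\sqcup J_-$ with both parts nonempty. The sphere
\[ S^{n+1}=\bigl(S(J_+,2)\times B(J_-,2)\bigr)\cup\bigl(B(J_+,2)\times S(J_-,2)\bigr), \]
with each half colored through its sphere factor, is a multisection of genus one. {\em Stabilization of type $\{J_+,J_-\}$} is connected sum with this multisection at an interior point of $\Sigma$.
\end{definition}

Since $\Sigma$ is connected, the result depends up to isotopy only on the type, and stabilizations commute.

\begin{theorem}[Uniqueness]\label{T:U}
Let $X$ be a connected manifold of dimension at least three, and let $T$ and $T'$ be multisections of $X$ that agree near $\p X$. After finitely many stabilizations of each, there is an isotopy of $X$, fixed near $\p X$, that carries $X_i$ to $X'_i$ for every $i$.
\end{theorem}

A {\em diagram} of a multisection of a closed orientable manifold consists of $\Sigma$ together with a cut system for each of the $n$ three-dimensional strata. Stabilization takes its connected sum with a torus on which each system is a meridian or a longitude, according to the partition.

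\begin{corollary}
Two multisection diagrams describe PL homeomorphic closed orientable manifolds if and only if they are related by stabilizations, handle slides within each system, and homeomorphisms of the surface. In dimension at most six the same holds for smooth manifolds and diffeomorphisms.
\end{corollary}

\begin{proof}
In the stated ranges a diagram determines the multisected manifold \cite[Section~3]{BCGM}. Any two cut systems of a handlebody are related by slides \cite{Joh}. Now apply Theorem~\ref{T:U}.
\end{proof}

\section{Discussion and examples}

\begin{itemize}
\item For $n=2$ there is one type of stabilization. For $n=3$ there are three, the unbalanced stabilizations of \cite{MSZ}, and doing one of each gives the stabilization of \cite{GK}.

\item In general there are $2^{n-1}-1$ types, and none can be omitted from Theorem~\ref{T:U}. For $I\neq[n]$ put $g_I=\dim H_1(X_I;\Z/2)$. A stabilization raises $g_I$ by one if $I$ contains $J_+$ or $J_-$, and otherwise leaves it unchanged. The indicator functions of the conditions $I\supset J$ are linearly independent, so the changes in the $g_I$ determine how many stabilizations of each type were made.

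\item In particular, if $T$ and $T'$ have the same $g_I$, then the same stabilizations can be used on both. Taking $T'=h(T)$ shows that every automorphism $h$ of $X$ fixed near $\p X$ is isotopic to one that preserves a stabilization of $T$.

\item The standard sphere $S([n],3)$ is a multisection of genus zero. Every multisection of $S^{n+1}$ has a stabilization isotopic to a connected sum of the genus one multisections above.

\item The exterior of a submanifold in bridge position is multisected \cite{CMRZ}. So two multisections that agree near such a submanifold are stably isotopic relative to it. We do not address the uniqueness of bridge positions in a fixed multisection \cite[Question~7.2]{CMRZ}, and we give no bound on the number of stabilizations.
\end{itemize}

\textbf{The plan of the proof.} Let $d=n+1$. We compare $T$ and $T'$ through colorings with many spare colors, using the local moves of Section~\ref{S:moves}. Then we remove the spare colors one at a time, and the moves descend as follows.
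\begin{center}
\begin{tabular}{l|l}
number of colors & moves \\ \hline
$d+2$ or more & flips and dipole moves\\
$d+1$ & dipole moves\\
$d$ & $(1,1)$--moves\\
$d-1$ & stabilizations
\end{tabular}
\end{center}
The descent is local, and the intermediate colorings need not be multisections. This is why no analogue of Waldhausen's theorem is required. We work in the PL category and pass to smooth manifolds in Section~\ref{S:smooth}.

\textbf{Earlier ideas.} Flips are dual to Pachner moves \cite{Pac}, and dipole moves come from Ferri and Gagliardi \cite{FG}. Izmestiev, Klee and Novik \cite{IKN} related balanced triangulations by allowing spare colors and then removing them. Our operation $R$ is dual to their diamond operation, which we continue two steps below $d+1$ colors. The holes of Section~\ref{S:exist} are modeled on the treatment of surface bundles in \cite{GK} and \cite{Mou}. Half-disks are used to describe stabilization in \cite{CMRZ}. The induction in Lemma~\ref{L:flips} follows the usual derivation of Pachner's theorem from stellar theory \cite{Lic}.

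\section{Colorings and moves}\label{S:moves}

Until Section~\ref{S:smooth} everything is PL. All modifications take place in the interior of $X$, and isotopies are fixed near $\p X$. The phrase ``related by'' certain moves allows their inverses and isotopies.

Collars and regular neighborhoods are always compatible with the strata. They are then unique up to isotopies preserving the coloring, by the usual derived neighborhood argument \cite{RS}. We use Alexander's trick one stratum at a time, to extend isomorphisms over strata that are balls.

Giving a new color to a regular neighborhood of an interior subpolyhedron $Z$ produces a coloring, and so does merging two colors. If we do the first and then merge the new color with $k$, we say that {\em $k$ eats $Z$}. If $Z$ is a component of a stratum and $k$ is a new color, we call this {\em truncation} of $Z$. By Alexander's trick, letting $k\in J$ eat the origin of $V_J\times\R^p$ changes the coloring only by a compactly supported isotopy.

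\textbf{Moves.} Let $J=J_+\sqcup J_-$ with both parts nonempty, and let $p,q\geq0$ satisfy $p+q=d+2-|J|$. Choose a linear function $\ell=\sum\lambda_j\xi_j$ on $V_J$, where the $\lambda_j$ are positive with sum $1$ on $J_+$ and negative with sum $-1$ on $J_-$. With $|u|=\sum|u_i|$, put
\[ M_t=\{(\xi,u,v)\in V_J\times\R^p\times\R^q : \ell(\xi)=t+|u|-|v|\}, \]
and color it through $\xi$. This is a copy of $\R^d$, and $M_{-1}$ and $M_1$ are isomorphic outside a ball. Replacing $M_{-1}$ by $M_1$ is a {\em $(p,q)$--move of type $(J_+,J_-)$}. Its inverse is a $(q,p)$--move of type $(J_-,J_+)$. A $(0,0)$--move is a {\em flip}, and a $(0,1)$-- or $(1,0)$--move is a {\em dipole move}.

Let $x$ and $y$ be the $J_+$-- and $J_-$--parts of $\xi$, each normalized to have $\lambda$--weighted mean zero. A point of $M_t$ has a color in $J_+$ exactly when $\max x+|u|+t\geq\max y+|v|$. So the move transfers a handle $B(J_+,p)\times B(J_-,q)$ from the colors $J_-$ to the colors $J_+$. The handle is colored through its second factor before the move and through its first factor afterwards. This description gives the following facts.

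\begin{itemize}
\item[(M1)] The move is determined by the core $D$ of the handle, which we call its {\em disk}. This is a properly embedded disk in $X_{J_-}$, with boundary $S(J_+,p)$ and a product neighborhood $D\times\R^q$. Any such disk defines a move. Up to isotopy, the move is the same as letting any one color in $J_+$ eat $D$.
\item[(M2)] The stratum $X_I$ gains a $p$--handle if $J_+\subset I\subsetneq J$, and is cut along $D\cap X_I$ if $J_-\subset I\subsetneq J$. The other strata, except $X_J$, keep their homeomorphism types. In particular, a flip only creates and deletes components that are balls.
\item[(M3)] Let $W$ be a component of $X_K$. A move of type $(J_+,J_-)$ on the frontier of $W$ has its disk in $X_{J_-\cup K}$. So it {\em lifts} to a move of type $(J_+,J_-\cup K)$ on $X$, with the same $p$ and $q$. The lift performs the given move on the frontier and preserves the homeomorphism type of $W$.
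\end{itemize}

The next lemma tells us what becomes of a move after truncating and merging.

\begin{lemma}\label{L:sweep}
Let $\rho$ be a coloring of $V_J$ by convex polyhedral cells with vertices near the origin, and let $\ell$ be generic. Merge some colors of $\rho$, so that at most one merged pair meets at any point, and color $M_t$ through $\xi$ using the result. As $t$ increases, this coloring changes by isotopy except when $t$ passes $\ell(w)$ for a vertex $w$.

Call a cell at $w$ {\em positive} if $\ell$ decreases along the edge from $w$ that is not in that cell, and {\em negative} otherwise. The change at $w$ is:
\begin{enumerate}
\item a $(p,q)$--move, if no merged pair meets at $w$;
\item a $(p+1,q)$--move, if a merged pair meets at $w$ and both its cells are positive;
\item a $(p,q+1)$--move, if both its cells are negative;
\item an isotopy, if its cells have opposite signs.
\end{enumerate}
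In the first three cases the positive colors form the first half of the type.
\end{lemma}

\begin{proof}
The function $t=\ell(\xi)-|u|+|v|$ is linear on each product of a cell of $\rho$ with an orthant. So its level sets form a cell-preserving product away from the vertices $(w,0,0)$. Near $w$ there are affine coordinates $\eta_j$ in which $\rho$ is standard and $\ell-\ell(w)=\sum\mu_j\eta_j$. The sign of the $j$th cell is the sign of $\mu_j$. This proves (1).

If cells $a$ and $b$ are merged, use the coordinates $\eta=\max(\eta_a,\eta_b)$ and $s=\eta_a-\eta_b$. The coloring does not depend on $s$, and
\[ \mu_a\eta_a+\mu_b\eta_b=(\mu_a+\mu_b)\eta-c(s), \]
where $c(s)=\mu_bs$ for $s\geq0$ and $c(s)=-\mu_as$ for $s\leq0$. If $\mu_a$ and $\mu_b$ are positive, then after rescaling $c(s)=|s|$, and $s$ is an extra $u$--coordinate. If they are negative, $s$ is an extra $v$--coordinate. Otherwise $c$ is a homeomorphism. We can then solve the equation of $M_t$ for $s$, and the family is a product.
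\end{proof}

Consider a $(p,2)$--move with disk $D$. A {\em half-disk} for it is a ball $\Delta\subset X_{J_-}$ with a product neighborhood $\Delta\times\R$ and with $\p\Delta=D\cup E$, where the part $E$ in the frontier of $X_{J_-}$ is isomorphic to $B(J_+,p)$.

\begin{lemma}\label{L:half}
A $(0,2)$--move with a half-disk is, up to isotopy, the inverse of a $(1,1)$--move. A $(1,2)$--move with a half-disk is a stabilization.
\end{lemma}

\begin{proof}
The product structures identify a regular neighborhood of $\Delta$ in $X$ with that of a standard half-disk in $V_J\times\R^{p+1}$. So this neighborhood is a standard ball about a point of $X_J$, and its pair with $\Delta$ is unique up to isomorphism.

Let $p=0$ and $k\in J_+$. Once $k$ has eaten $D$, the rest of $\Delta$ is a disk with boundary $S(J_+,1)$, and eating it is a $(1,1)$--move. Together the two moves let $k$ eat a standard ball about a point of $X_J$, which is an isotopy.

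For $p=1$ it suffices to make the move in $S([n],3)$. There the colors $J_+$ fill a hemisphere $B(J_+,1)\times B(J_-,2)$ and the colors $J_-$ fill a second copy of it. The move transfers a neighborhood of $B(J_+,1)\times\{0\}$ from the second hemisphere to the first. The first becomes $S(J_+,2)\times B(J_-,2)$ and the second becomes $B(J_+,2)\times S(J_-,2)$.
\end{proof}

\section{Existence via removing colors}\label{S:exist}

Let $G$ be a coloring with colors $0,1,\dots,m$, where $0$ does not occur on $\p X$. Truncate $X_{\{0,\dots,m-1\}}$, then what remains of $X_{\{0,\dots,m-2\}}$, and so on, ending with $X_0$. Give the temporary color $k'$ to the neighborhood of $X_{\{0,\dots,k-1\}}$, and call the resulting coloring $G^\sharp$. Finally merge $k'$ with $k$ for $1\le k\le m$. The result $R(G)$ has colors $1,\dots,m$ and is well defined up to isotopy. If $X_0$ is empty, then $R(G)=G$.

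In a standard chart we can take $G^\sharp$ to be the following convex coloring $\rho$. Choose $0<\epsilon_2\ll\dots\ll\epsilon_m\ll1$ and put
\[ g_1=\xi_0,\qquad g_{k+1}=\tfrac12(g_k+\xi_k)+\epsilon_{k+1}. \]
Thus $g_k$ is a weighted mean of $\xi_0,\dots,\xi_{k-1}$ plus a small constant. Among all the $\xi_k$ and $g_k$ with $k\geq1$, color $k$ is where $\xi_k$ is largest and color $k'$ is where $g_k$ is largest. A function that involves a color absent from the chart is omitted.

\begin{lemma}\label{L:shape}
Let $F=X_{\{0,\dots,m-1\}}$, a stratum of $G$.
\begin{enumerate}
\item Each component of a stratum of $G^\sharp$ is the product of a polytope with a component of a stratum of $G$.
\item For $k<m$, the colors $k$ and $k'$ are disjoint.
\item The color $m'$ is $F\times Q$, where $Q$ is an $(m-1)$--cube. It meets the colors $k$ and $k'$ along a pair of opposite facets of $Q$ for each $k<m$, and it meets $m$ along $\p F\times Q$.
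\end{enumerate}
\end{lemma}

\begin{proof}
Each new stratum of a truncation is the product of an old stratum with a simplex, which gives (1). If $\xi_k=g_k$ and $k<m$, then $g_{k+1}$ exceeds both, which gives (2).

For (3), use the coordinates $x_k=\frac12(\xi_k-g_k)$ and write $x'=(x_1,\dots,x_{m-1})$. Since $\max(\xi_k,g_k)=g_{k+1}-\epsilon_{k+1}+|x_k|$, the color $m'$ is given by $x_m\leq0$ and
\[ |x_k|\leq\epsilon_{k+1}+g_m-g_{k+1}\qquad(1\le k<m). \]
The right side depends only on $x_{k+1},\dots,x_{m-1}$, and it is positive when the later inequalities hold. So these inequalities define a combinatorial cube $Q$.
\end{proof}

Note also that on the half-space $x_m\leq0$ the coloring $\rho$ depends only on $x'$. For a face $\varphi$ of $Q$, let $A(\varphi)\subset[m-1]$ be its set of {\em directions}, that is, the coordinates that vary on it in the cube structure. In $R(G)$, the product $F\times\varphi$ lies in the stratum with colors $[m]\setminus A(\varphi)$.

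Now let $m=n=d-1$, so that $F$ is a surface. Let $\chi$ be a face of $Q$ with $k\in A(\chi)$, and let $z$ be an interior point of $F$. A {\em hole} $(k,\chi)$ is made by letting $k$ eat $\{z\}\times\chi$. It is {\em full} if $\chi=Q$. Different holes are made at different points, and they can be moved within a component of $F$ by isotopies. Let $R^*(G)$ be $R(G)$ with one full hole of each color $1,\dots,n-1$ in each component of $F$.

Call a coloring {\em cellular} if every component of every stratum is either a ball disjoint from $\p X$ or a collar on its intersection with $\p X$. To build one, give a collar on $\p X$ the product of a given boundary coloring, and let $X^-$ be the rest of $X$. Choose a triangulation $\K$ of $X^-$ in which the strata of $\p X^-$ are subcomplexes. Give the dual cell of each vertex its own new color. We denote this cellular coloring by $G(\K)$.

\begin{proof}[Proof of Theorem~\ref{T:E} in the PL category]
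Start with $G(\K)$, and use $R$ to remove the colors outside $[n]$ one at a time. While there are at least $d+2$ colors, the central stratum $\p F$ is empty. By Lemma~\ref{L:shape}, no adjacent colors are merged and the coloring stays cellular. With $d+1$ colors, $\p F$ is finite, so merging glues strata along faces of $Q$. This amounts to attaching $1$--handles. We thus reach a coloring $G$ with colors $0,\dots,n$ in which all strata are $1$--handlebodies. The strata of $G^\sharp$ are then $1$--handlebodies too. We check that $R^*(G)$ is a multisection. Let $I\subsetneq[n]$.

Suppose $n\notin I$. Then the stratum $X_I$ of $R(G)$ is a disjoint union of strata of $G^\sharp$. A hole of color $k\notin I$ does not change its homeomorphism type. A hole of color $k\in I$ attaches $1$--handles that run across $Q$ in the direction $k$.

Suppose $n\in I$. Then $X_I$ is obtained from strata of $G^\sharp$ by gluing on the products $F\times\varphi$ with $A(\varphi)=[n]\setminus I$, along $\p F\times\varphi$. Each hole removes a disk from $F$. If its color is in $I$, it also adds copies of the product of a circle with a ball, which are glued to the new boundary. If its color is not in $I$, the new boundary stays free. Since $I\neq[n]$, each component of $F$ has a hole of the second kind. So the punctured surface is obtained from a collar on its glued boundary circles by attaching $0$-- and $1$--handles. Hence $X_I$ is a $1$--handlebody.
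\end{proof}

\section{Colorings and cell decompositions}\label{S:cells}

In this section the supply of colors is unlimited. New colors may be drawn from any given infinite set, and $X$ may be disconnected and of any dimension.

We use the Alexander--Newman theorem in the following form: two triangulations of a PL ball that agree on the boundary are related by stellar subdivisions at interior simplices, their inverses, and isomorphisms fixed on the boundary \cite[Sections~3 and~4]{Lic}.

\begin{lemma}\label{L:flips}
Two cellular colorings of $X$ that agree near $\p X$ are related by flips.
\end{lemma}

\begin{proof}
We use induction on $d$. In dimension zero a flip changes the color of a point, and the claim is clear.

{\em Step 1. In a cellular coloring, truncating an interior component $W$ of a stratum $X_K$ is achieved by flips.} If $W$ is a point, truncation is itself a flip. Otherwise, by induction, flips turn the frontier of $W$ into a standard sphere $S(J,0)$. We choose them to avoid the colors in $K$ and the color used for truncation. Lift them to $X$ by (M3). Now $W$ is the disk of a flip of type $(J,K)$, which deletes it. This gives a sequence of flips from the given coloring to a coloring $G_1$, along which $W$ persists until the last step.

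Truncate $W$ throughout this sequence. In the chart of each flip, truncation adds a convex cell, on which the mean of the $\xi_k$ with $k\in K$, plus $\epsilon$, is largest. By Lemma~\ref{L:sweep}(1), the truncated colorings are again related by flips. The last of them is $G_1$. So both the given coloring and its truncation are related to $G_1$.

{\em Step 2. Every cellular coloring is related by flips to some $G(\K)$.} The components that meet $\p X$ form a collar with a product coloring, as one sees by applying uniqueness of collars to the strata in order of increasing dimension. After an isotopy, its complement is a fixed $X^-$. The interior components form a regular cell structure on $X^-$. Truncate all of them in order of increasing dimension. The colorings stay cellular, and the last one is isotopic to $G(\K)$, where $\K$ is the barycentric subdivision of this cell structure.

{\em Step 3. Any two colorings $G(\K)$ are related by flips.} Renaming the color of a vertex is a truncation. So is stellar subdivision at a simplex $\sigma$. Indeed, the new coloring and the truncation of the cell dual to $\sigma$ agree away from the star of $\sigma$, and near the star their strata are balls with the same incidences. They are isotopic by Alexander's trick.

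Two triangulations have a common subdivision, so it remains to compare $\K$ with a subdivision $\K'$. Let $\K_r$ agree with $\K'$ on the $r$--skeleton of $\K$ and be obtained by coning in the higher simplices. Then $\K_0$ is a barycentric subdivision of $\K$, which is a sequence of stellar subdivisions, and $\K_d=\K'$. To pass from $\K_{r-1}$ to $\K_r$, apply the Alexander--Newman theorem in each $r$--simplex of $\K$ and extend by coning. The isomorphisms that occur are isotopic to the identity by Alexander's trick, and the strata of $\p X^-$ remain subcomplexes throughout.
\end{proof}

\begin{proposition}\label{P:many}
Two colorings of $X$ that agree near $\p X$, and in which all strata are $1$--handlebodies, are related by flips and dipole moves.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:flips} it suffices to make each coloring cellular. Among the components of strata that are neither interior balls nor collars, let $W\subset X_K$ have the smallest dimension $r$. Its frontier $M$ is then cellular.

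Cutting $W$ along the cocores of its $1$--handles leaves balls and collars. Their frontier $M'$ contains a pair of disks for each cocore. Give $M'$ a coloring $G(\K)$ with $\K$ fine, using new colors in the interior. After an isotopy, the disks are standard balls about far apart points of zero-dimensional strata. Rename colors so that paired disks match under the gluing. This induces a cellular coloring of $M$ in which the boundary of each cocore is a standard sphere $S(J,0)$.

By Lemma~\ref{L:flips}, flips carry the given coloring of $M$ to this one, up to an isotopy of $M$ that we extend over $W$. Lift these flips to $X$. Each cocore is now the disk of a $(0,1)$--move of type $(J,K)$. Making these moves cuts $W$ into balls and collars with cellular frontier $M'$. By (M2), the only other effect of all these moves is to create or delete ball components. So the number of components that are neither interior balls nor collars has dropped, and we repeat.
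\end{proof}

\section{Uniqueness}\label{S:unique}

We follow the moves of Proposition~\ref{P:many} through the construction of Section~\ref{S:exist}. Two observations about cubes will be used repeatedly.

\textbf{Sweeping the cube.} Consider a $(p,1)$--move on $G$ that involves all the colors $0,\dots,m$ and has $m\in J_-$. In the coordinates of Lemma~\ref{L:shape} we have $\ell=\ell_0(x')+2\lambda_mx_m$ with $\lambda_m<0$. So $(x',u,v)$ are coordinates on $M_t$, and the half-space $x_m\leq0$ becomes the region
\[ \ell_0(x')\leq t+|u|-|v|. \]
On this region the coloring depends only on $x'$. By Lemma~\ref{L:shape}(2), each vertex of $\rho$ lies in both $m$ and $m'$, so it is a vertex $w$ of $Q\times\{0\}$. The cell $m$ is negative there.

By Lemma~\ref{L:sweep}, when $t$ passes $\ell_0(w)$ the merged coloring changes either by an isotopy or by a $(p,2)$--move. In the second case, let $\varphi$ be the face of $Q$ spanned by the edges on which $\ell_0$ decreases from $w$. The positive colors are $A(\varphi)$. Just before the move, its disk $D$ is the part of the {\em block}
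\begin{equation}\label{E:block}
C=\{x'\in\varphi,\ v=0,\ \ell_0(x')\leq t+|u|\}
\end{equation}
on which equality holds. This block is $\varphi\times\R^p$ with a small neighborhood of $(w,0)$ removed, and it has a product neighborhood in the $v$--direction. We will make it into a half-disk.

\textbf{Eating a face.} Let $\chi$ be a face of $Q$ with a vertex $b$ and a direction $k$. Suppose that near $\{z\}\times\chi$ the coloring is the product of $\R^q$ with the coloring near $\chi$. Then $k$ can eat $\{z\}\times\chi$ by eating the faces $\varphi\subset\chi$ with $b\in\varphi$ and $k\in A(\varphi)$, in order of increasing dimension. When the turn of $\varphi$ comes, what is left of it is the product of an interval in the direction $k$ with a corner of the cube in the other directions. This disk has boundary $S(A(\varphi),1)$. So each step is a $(1,q)$--move.

\begin{lemma}\label{L:descend}
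Let $G$ and $G'$ have colors $0,\dots,m$ and differ by a flip or a dipole move. If $m\geq d+1$, then $R(G)$ and $R(G')$ are related by flips and dipole moves. If $m=d$, they are related by $(1,1)$--moves.
\end{lemma}

\begin{proof}
If the move does not involve all the colors, no merged pair meets in its chart, and Lemma~\ref{L:sweep}(1) applies. A flip that involves all the colors has $m=d+1$, and Lemma~\ref{L:sweep} turns it into dipole moves.

There remains a dipole move with $m=d$, which we may take to be a $(0,1)$--move. If $m\in J_+$, then the cell $m$ is positive at every vertex of $\rho$, and Lemma~\ref{L:sweep} gives $(1,1)$--moves. If $m\in J_-$, we get $(0,2)$--moves, each with a block \eqref{E:block}. This block is a cube $\varphi$ with the corner at $w$ removed.

Choose $k\in A(\varphi)$, and let $b$ be the vertex of $\varphi$ opposite to $w$. Let $k$ eat, at $v=0$, all the proper faces of $\varphi$ that contain $b$ and have the direction $k$. These faces miss $w$. So this is a sequence of $(1,1)$--moves away from $D$, and they commute with the $(0,2)$--move. Afterwards the rest of $\varphi$ has boundary $S(A(\varphi),1)$, and $w$ is one of its two central points. Hence the rest of the block is a half-disk. By Lemma~\ref{L:half}, the $(0,2)$--move is now the inverse of a $(1,1)$--move.
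\end{proof}

From now on $m=n$. For colorings with colors in $[n]$, write $T\sim T'$ if they are related by stabilizations. Given a vertex $b$ of a cube with ordered directions, let $\psi_j$ be the face through $b$ whose directions are those $\geq j$.

\begin{lemma}\label{L:sphere}
Let $B$ be a ball whose boundary is colored as $S(J,r)$, with $r\geq2$. Let $\varphi$ be a cube with a vertex $b$ and an ordered set $A$ of directions disjoint from $J$. Color $\p(B\times\varphi)$ by coloring $\p B\times\varphi$ through $\p B$, and giving color $j$ to the product of $B$ with each of the two facets transverse to the direction $j$. For each $j\in A$, let $j$ eat $\{z_j\}\times\psi_j$, where the $z_j$ are distinct central points of $\p B$. The result is isomorphic to $S(J\cup A,r)$.
\end{lemma}

\begin{proof}
Suppose first that $A=\{j\}$. The color $j$ consists of two balls joined by a $1$--handle, so it is a ball. Its complement is the product of an interval with the complement in $\p B$ of a standard ball about $z_j$. That is $B(J,r-1)\times[0,1]\cong B(J,r)$. The color $j$ in $S(J\cup\{j\},r)$ has the same description, so the two spheres are isomorphic.

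In general, add the directions one at a time in increasing order. When $j$ is added, the point given by $z_j$ and the earlier coordinates of $b$ is central in the sphere built so far. The color $j$ eats the arc over this point, and the later steps multiply this arc by the later directions.
\end{proof}

Here is how we use this lemma. Let $\varphi$ be a face of $Q$ through $b$, let $k,l\in A(\varphi)$, and let $\gamma$ be an arc in $F$. Color $\p(\gamma\times\varphi)$ by the colors of the facets of $\varphi$, with the colors $k$ and $l$ on the two ends. Let $B$ be the product of $\gamma$ with the face through $b$ in the directions $k$ and $l$. Then $\p B$ is $S(\{k,l\},2)$: it is a circle if $k=l$, and otherwise it is a $2$--sphere divided into two disks. By Lemma~\ref{L:sphere}, $\p(\gamma\times\varphi)$ becomes $S(A(\varphi),2)$ once each remaining direction $j$ has eaten $\{z_j\}\times\psi'_j$. Here the $z_j$ are distinct interior points of $\gamma$, and $\psi'_j$ is the face through $b$ whose directions are those $\geq j$ in $A(\varphi)\setminus\{k,l\}$.

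The face $\psi'_j$ lies in the boundary of $\varphi$ and in the face $\psi_j$ of $Q$. So if this component of $F$ has a hole $(j,\chi)$ with $\chi\supset\psi_j$, we can make the required change by an isotopy. Move the hole next to $z_j$. Then tilt it, by moving its position in $F$ by an amount that depends on $x'$, until it bites into $\gamma\times\varphi$ just along $\{z_j\}\times\psi'_j$. We call this {\em notching}.

\begin{lemma}\label{L:holes}
Fix a vertex $b$ of $Q$. Suppose that a component of $F$ has, for each $j\in[n-1]$, a hole $(j,\chi_j)$ with $\chi_j\supset\psi_j$. Then adding a further hole $(k,\chi)$ with $b\in\chi$ to this component is a sequence of stabilizations.
\end{lemma}

\begin{proof}
Make the new hole at $z$ one face at a time, as above. The step for a face $\varphi$ is a $(1,2)$--move, whose disk $D$ is what is left of $\{z\}\times\varphi$. Let $l=\min A(\varphi)$, so that $\varphi\subset\psi_l\subset\chi_l$. Join $z$ to the hole $(l,\chi_l)$ by an arc $\gamma$ that misses the other holes, and notch $\gamma\times\varphi$.

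Let $\Delta$ be the part of $\gamma\times\varphi$ that has not been eaten. It is a ball with a product neighborhood in its stratum. Its far end has color $l$, and its near end has color $k$ except for $D$. If $D$ were given the color $k$ as well, $\p\Delta$ would be $S(A(\varphi),2)$. In this sphere $D$ lies along an arc of the central circle, and its complement is isomorphic to the complement of a standard ball about a central point. So $\p\Delta$ is the union of $D$ and a copy of $B(A(\varphi),1)$. Thus $\Delta$ is a half-disk, and Lemma~\ref{L:half} applies.
\end{proof}

In particular, we can add or remove full holes as long as each component of $F$ keeps a full hole of every color.

\begin{lemma}\label{L:band}
If $G$ and $G'$ have colors $0,\dots,n$ and differ by a $(1,1)$--move, then $R^*(G)\sim R^*(G')$.
\end{lemma}

\begin{proof}
The move involves all the colors. Exchanging $G$ and $G'$ if necessary, we may assume that $n\in J_-$. By (M2), the move attaches a band to $F$, with core $\{v=0\}$. Use Lemma~\ref{L:holes} to add a full hole of every color beyond each foot of the band. We place these holes where $|u|$ is large, so that the coloring near them is a product for all $t\in[-1,1]$.

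Now let $t$ increase. We meet a sequence of $(1,2)$--moves, each with a block \eqref{E:block}. This block is $\varphi\times\R$ with a neighborhood of $(w,0)$ removed. Choose $k\in A(\varphi)$, and move a hole of color $k$ onto the line $v=0$ on each side of the band. These two holes cut off a compact part of the block. Notch it, using the other holes.

Let $\Delta$ be the resulting ball. If the neighborhood of $(w,0)$ were restored, its boundary would be $S(A(\varphi),2)$, and $(w,0)$ would be a central point. So $\p\Delta$ is the union of $D$ and a copy of $B(A(\varphi),1)$. By Lemma~\ref{L:half}, the move is a stabilization.

At the end we have $R(G')$ with at least one full hole of every color in each component of its surface $F$. Remove the surplus holes by Lemma~\ref{L:holes}.
\end{proof}

Given a multisection $T$, let $G_T$ be the coloring obtained by letting a new color $0$ eat an interior point of $\Sigma$. All the strata of $G_T$ are $1$--handlebodies: the new ones are balls or a circle, and the connected surface $\Sigma$ has lost a disk.

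\begin{lemma}\label{L:start}
$R^*(G_T)\sim T$.
\end{lemma}

\begin{proof}
The coloring $G_T$ is the connected sum of $T$ with $S=S(\{0,\dots,n\},2)$, taken at a point of the stratum $S_{[n]}$. So $R(G_T)=T\,\sharp\,R(S)$, and $F$ is a disk.

By Lemma~\ref{L:shape}, the strata of $S^\sharp$ are balls, except for the products of the circle $\p F$ with the faces of $Q$. Compare this with $\p(B^3\times Q)$, where $\p B^3$ is divided into two disks colored $n$ and $n'$, and the facets of $Q$ supply the other colors. The strata have the same incidences. So the identification of $F\times Q$ with the color $n'$ extends over them by Alexander's trick. Thus $R(S)$ is the sphere of Lemma~\ref{L:sphere} with $\p B=S(\{n\},3)$, before any eating.

By that lemma, adding the holes $(j,\psi_j)$ for $j\in[n-1]$ turns $R(S)$ into $S([n],3)$. It therefore turns $R(G_T)$ into a coloring isotopic to $T$. By Lemma~\ref{L:holes} we can now add a full hole of every color, and then remove the holes $(j,\psi_j)$. This leaves $R^*(G_T)$.
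\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:U} in the PL category]
By Proposition~\ref{P:many}, $G_T$ and $G_{T'}$ are joined by a sequence of flips and dipole moves, which uses finitely many colors. Remove the colors outside $\{0,\dots,n\}$ from the whole sequence, one at a time, by applying $R$ with the color to be removed in the role of $0$. This does not change $G_T$ or $G_{T'}$. By Lemma~\ref{L:descend}, we end with a sequence of $(1,1)$--moves from $G_T$ to $G_{T'}$. Lemmas~\ref{L:band} and~\ref{L:start} give
\[ T\sim R^*(G_T)\sim R^*(G_{T'})\sim T'. \]
Stabilizations and their inverses preserve connectedness of the central surface. So at every stage of this chain, stabilizations are determined by their types and commute. We may therefore do all the stabilizations before all their inverses, which gives a common stabilization of $T$ and $T'$.
\end{proof}

\section{The smooth case}\label{S:smooth}

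A {\em family of smoothings} of a PL manifold $N$ over $P$ is a compatible smooth structure on $N\times P$ for which the projection to $P$ is a submersion. We use two facts from smoothing theory. For the passage from PL to smooth manifolds they hold in every dimension; see \cite{BL}, \cite[Essay~V]{KS}, and the exposition in \cite{Lur}.
\begin{itemize}
\item[(a)] Families of smoothings of a PL $r$--manifold without boundary are classified up to deformation by families of sections of a bundle with fiber $PL_r/O_r$. This also holds relative to a neighborhood of a closed subpolyhedron, and a deformation given near such a subpolyhedron extends to the whole manifold. Taking the product with $\R$ corresponds to the map $PL_r/O_r\to PL_{r+1}/O_{r+1}$.
\item[(b)] $\pi_i(PL_{r+1}/O_{r+1},PL_r/O_r)=0$ for $i\leq r+1$.
\end{itemize}

A PL coloring has a system of product neighborhoods of its strata, with fibers the $V_I$, which are compatible near the smaller strata. By uniqueness of collars, this system is unique up to shrinking and isotopy preserving the coloring. Call a smoothing {\em adapted} if it is a product on each of these neighborhoods. The coloring is then smooth.

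\begin{lemma}\label{L:smooth}
Let $N$ be a colored PL $d$--manifold, and let $P$ be a point or an interval. A family of smoothings over $P$ that is adapted over $\p P$ and near $\p N$ can be deformed, relative to these, to an adapted family.
\end{lemma}

\begin{proof}
Treat the strata in order of increasing dimension. The untreated part of an $r$--dimensional stratum has a product neighborhood $Y\times\R^{d-r}$. The family is already a product over $\p P$ and near the ends of $Y$. By (a), the obstructions to deforming it to a product lie in the $i$th relative cohomology groups of $Y\times P$ with coefficients in $\pi_i(PL_d/O_d,PL_r/O_r)$. Since $\dim(Y\times P)\leq r+1$, they vanish by (b). Extend the deformation to $N$ and continue.
\end{proof}

Conversely, a smooth coloring of $X$ can be {\em triangulated}: there is a piecewise differentiable homeomorphism $\tau\colon N\to X$ under which it pulls back to a PL coloring with an adapted smoothing. To construct $\tau$, triangulate the smallest strata, extend as a product over their tubular neighborhoods, and continue with the relative form of Whitehead's theorem \cite{Mun}. We can prescribe $\tau$ on a collar of $\p X$.

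\begin{proof}[Proof of Theorem~\ref{T:E} in the smooth category]
Triangulate $X$ so as to triangulate the product coloring on a collar of $\p X$. Extend this coloring to a PL multisection, and apply Lemma~\ref{L:smooth} with $P$ a point. The deformed smoothing is diffeomorphic to $X$ relative to the boundary, so we obtain a smooth coloring of $X$ whose proper strata are PL $1$--handlebodies. The same product argument smooths their cocores, and smoothings of balls and collars are standard. So these strata are smooth $1$--handlebodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:U} in the smooth category]
Triangulate $T$ and $T'$ by maps $\tau_0$ and $\tau_1$ that agree near the boundary. By Whitehead's uniqueness theorem \cite{Mun}, we may assume that they have the same source $N$ and are joined by a piecewise differentiable isotopy $\tau_t$ fixed near $\p N$. By the PL case, the two pulled back multisections become isotopic after stabilizations. Each stabilization takes place in a standard chart. So it can be made on the smooth multisection as well, at the cost of changing $\tau_0$ or $\tau_1$ by an isotopy in that chart.

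After composing with a PL isotopy, we may therefore assume that $\tau_0$ and $\tau_1$ carry one and the same PL multisection, with the same product neighborhoods, to the stabilized $T$ and $T'$. The isotopy $\tau_t$ defines a family of smoothings of $N$ over $[0,1]$. By Lemma~\ref{L:smooth} it deforms, relative to its ends and to $\p N$, to an adapted family.

This deformation is a smooth bundle over a square, with compact fiber. It is trivialized as $X$ over three sides of the square, by $\tau_0$, $\tau_t$ and $\tau_1$, and also near the boundary of the fiber. Extend the trivialization over the square. Over the fourth side we obtain a smooth family of colorings of $X$ that joins the stabilized $T$ to the stabilized $T'$. A lift of $\p/\p t$ tangent to all the strata, and constant near $\p X$, integrates to the required isotopy.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCGM} F.~Ben Aribi, S.~Courte, M.~Golla and D.~Moussard, {\em Multisections of higher-dimensional manifolds}, arXiv:2303.08779.

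\bibitem{BL} D.~Burghelea and R.~Lashof, {\em The homotopy type of the space of diffeomorphisms I, II}, Trans. Amer. Math. Soc. 196 (1974), 1--36 and 37--50.

\bibitem{CMRZ} S.~Courte, D.~Moussard, Q.~Ren and X.~Zhou, {\em Multisections and bridge positions in arbitrary dimensions}, arXiv:2608.00460.

\bibitem{Dis} R.~Dissler, {\em Relative multisections of higher-dimensional manifolds with boundary}, arXiv:2608.22407.

\bibitem{FG} M.~Ferri and C.~Gagliardi, {\em Crystallisation moves}, Pacific J. Math. 100 (1982), 85--103.

\bibitem{GK} D.~Gay and R.~Kirby, {\em Trisecting $4$--manifolds}, Geom. Topol. 20 (2016), 3097--3132.

\bibitem{IKN} I.~Izmestiev, S.~Klee and I.~Novik, {\em Simplicial moves on balanced complexes}, Adv. Math. 320 (2017), 82--114.

\bibitem{Joh} K.~Johannson, {\em Topology and combinatorics of $3$--manifolds}, Lecture Notes in Math. 1599, Springer, 1995.

\bibitem{KS} R.~Kirby and L.~Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

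\bibitem{Lic} W.~B.~R.~Lickorish, {\em Simplicial moves on complexes and manifolds}, Geom. Topol. Monogr. 2 (1999), 299--320.

\bibitem{Lur} J.~Lurie, {\em Topics in geometric topology}, course notes (18.937), 2009, Lectures 17--23.

\bibitem{MSZ} J.~Meier, T.~Schirmer and A.~Zupan, {\em Classification of trisections and the generalized Property R conjecture}, Proc. Amer. Math. Soc. 144 (2016), 4983--4997.

\bibitem{Mou} D.~Moussard, {\em Multisections of surface bundles and bundles over the circle}, arXiv:2305.05619.

\bibitem{Mun} J.~Munkres, {\em Elementary differential topology}, Ann. of Math. Stud. 54, Princeton Univ. Press, 1966.

\bibitem{Pac} U.~Pachner, {\em P.L. homeomorphic manifolds are equivalent by elementary shellings}, European J. Combin. 12 (1991), 129--145.

\bibitem{Rei} K.~Reidemeister, {\em Zur dreidimensionalen Topologie}, Abh. Math. Sem. Univ. Hamburg 9 (1933), 189--194.

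\bibitem{RS} C.~Rourke and B.~Sanderson, {\em Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Sin} J.~Singer, {\em Three-dimensional manifolds and their Heegaard diagrams}, Trans. Amer. Math. Soc. 35 (1933), 88--111.

\end{thebibliography}

\end{document}
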